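\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ball}{\mathbb{B}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dH}{\,\mathrm{d}\mathcal{H}^2}
\newcommand{\dx}{\,\mathrm{d}x}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Hv}{\mathrm{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cyc}{\sum_{\mathrm{cyc}}}

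\begin{document}

\title[Mean curvature flow with quadruple junctions]{Existence and weak-strong uniqueness for multiphase mean curvature flow with quadruple junctions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the motion by mean curvature of a partition of three-dimensional space, the classical model for the growth of grains in a polycrystal. A typical partition contains points at which four phases meet. Such points have been excluded both from the existence theory for classical solutions and from the uniqueness theory. We prove that every $C^{1,\alpha}$ cluster with triple lines and quadruple junctions which obeys Herring's angle condition evolves by a strong solution for a short time, and that every varifold solution with the same initial data coincides with it for as long as it stays regular. Uniqueness is obtained from the relative entropy for interfaces of Fischer and Hensel. Since the curvature cannot be expected to remain bounded at a quadruple junction, we modify this functional and control the resulting singular terms by a Hardy inequality for partitions of finite perimeter.
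\end{abstract}

\maketitle

\section{Introduction}

When a polycrystal is heated, its grain boundaries move so as to lower the total interfacial energy. In three dimensions, grain boundaries meet in threes along curves, and these curves end in points at which four grains touch. Such quadruple junctions are stable under perturbations. Together with triple lines, they are also the only singularities of soap films \cite{Taylor}. Nevertheless, to our knowledge the basic model of grain growth has not been shown to be well posed in their presence, even for a short time.

The model goes back to Mullins \cite{Mullins}. Space is divided into phases $\Omega_1,\dots,\Omega_P$. The interface $\Gamma_{ij}$ between $\Omega_i$ and $\Omega_j$ carries a surface tension $\sigma_{ij}$ and a unit normal $n_{ij}$ pointing into $\Omega_j$. With $V_{ij}$ the normal speed and $\Hv$ the mean curvature vector, the equations are
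\begin{subequations}\label{MCF}
\begin{align}
V_{ij}&=\Hv\cdot n_{ij}&&\text{on }\Gamma_{ij},\label{motion}\\
\sigma_{ij}n_{ij}+\sigma_{jk}n_{jk}+\sigma_{ki}n_{ki}&=0&&\text{where the phases $i,j,k$ meet.}\label{Herring}
\end{align}
\end{subequations}
Equation \eqref{Herring} is Herring's angle condition. The system is a gradient flow of the energy $\sum_{i<j}\sigma_{ij}\mathcal H^2(\Gamma_{ij})$.

We show that \eqref{MCF} is locally well posed for clusters in $\R^3$ with quadruple junctions. Theorem~\ref{ThmExistence} provides a strong solution, with no compatibility condition on the initial data beyond \eqref{Herring}. Theorem~\ref{ThmUniqueness} shows that it is the only solution in a class of varifold solutions.

\subsection{Classical solutions to multiphase mean curvature flow}
For networks of curves in the plane, short-time existence is due to Bronsard and Reitich \cite{BR}; see also Mantegazza, Novaga, and Tortorelli \cite{MNT}. Surfaces meeting along triple lines have been treated by Freire \cite{Freire} in the case of graphs, by Depner, Garcke, and Kohsaka \cite{DGK}, and by Schulze and White \cite{SW}. In all of these works each interface has a smooth boundary, which rules out quadruple junctions. We recall an announcement of work on surface clusters by Baldi, Haus, and Mantegazza, but we are not aware of a published version.

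At a quadruple junction, six surfaces with corners are coupled along four free boundaries, and the corners limit the regularity. For equal surface tensions, the linearization of \eqref{MCF} at the tetrahedral cone has stationary solutions which are homogeneous of degree $\pi/\arccos(-\frac13)\approx1.64$, see Remark~\ref{RemSingular}. One therefore has to work with solutions whose curvature may be unbounded at all times.

\subsection{Weak solution concepts and (non-)uniqueness}
Weak solutions are available in much greater generality. Building on Brakke \cite{Brakke}, Kim and Tonegawa \cite{KT} constructed global multiphase Brakke flows. Stuvard and Tonegawa \cite{ST} obtained such flows with the additional property that the phases are transported by the mean curvature. BV solutions arise, under an assumption of energy convergence, from the thresholding scheme \cite{LO} and from the vectorial Allen--Cahn equation \cite{LS}. Laux and Takasao \cite{LT} recently proved unconditional convergence of an Allen--Cahn system to a Brakke flow.

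Weak solutions need not be unique after a topological change, so the natural question is whether they are unique before one. Fischer, Hensel, Laux, and Simon \cite{FHLS} proved this for planar networks, and Hensel and Laux \cite{HL} proved it for double bubbles in $\R^3$. The argument in \cite{FHLS} applies in any dimension to flows which admit a gradient flow calibration. Such a calibration contains a Lipschitz extension of the normals, and so requires bounded curvature.

\subsection{Relative entropies for interfaces}
Our uniqueness proof starts from the work of Fischer and Hensel \cite{FH} on two viscous fluids with surface tension. They compare an arbitrary interface with a smooth one by the quantity $\int 1-\xi\cdot n\dH$, where $\xi$ extends the normal of the smooth interface. They supplement it with the excess mass of the varifold and a volume error weighted by the distance. The sum is the energy plus a linear functional of the phase, so its time derivative can be computed for weak solutions. A similar functional for curves was used earlier by Jerrard and Smets \cite{JS}.

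For several phases one takes differences $\xi_i-\xi_j$. This is the idea of \cite{FHLS}, and in the static case that of the paired calibrations of Lawlor and Morgan \cite{LM}. Rotated frames near triple junctions appear in \cite{FHLS,HL}. Jacobi fields on polyhedral cones were studied by Colombo, Edelen, and Spolaor \cite{CES}, and the metric graph in the proof of Lemma~\ref{LemSpectrum} is the one used by Shenfeld and van Handel \cite{SvH} for Minkowski's quadratic inequality. Our contributions are the parabolic theory at a quadruple junction, a form of the relative entropy which tolerates unbounded curvature, and the Hardy inequality of Proposition~\ref{PropHardy}.

\section{Main results}

As in \cite{FHLS}, we assume that $\sigma_{ij}=|q_i-q_j|$ for affinely independent points $q_1,\dots,q_P\in\R^{P-1}$. This includes equal surface tensions. The exponent $\alpha_*\in(0,1]$ is defined in \eqref{alphastar} and depends only on the surface tensions. If they are equal and $P\ge4$, then $\alpha_*\approx0.64$.

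\begin{theorem}[Existence of strong solutions]\label{ThmExistence}
Let $0<\alpha<\alpha_*$, and let $\chi^0$ be a regular cluster of class $C^{1,\alpha}$ in the sense of Definition~\ref{DefCluster}. Then there exist $T>0$ and a strong solution to \eqref{MCF} on $[0,T]$ in the sense of Definition~\ref{DefStrong} with initial data $\chi^0$. In particular, the solution is a regular cluster of class $C^{1,\alpha}$ at every time.
\end{theorem}

\begin{theorem}[Weak-strong uniqueness and stability]\label{ThmUniqueness}
Let $\bar\chi$ be a strong solution and let $(\chi,\mu)$ be a varifold solution in the sense of Definition~\ref{DefVarifold}, both on $[0,T]$. There are constants $M,C,T_0>0$, depending only on $\bar\chi$ and the surface tensions, such that the relative entropy \eqref{DefE} satisfies
\begin{equation}\label{stability}
0\le\cE(t)\le C\cE(s)\qquad\text{for }0<s\le t\le T_0.
\end{equation}
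If the two solutions have the same initial data, then $\chi(t)=\bar\chi(t)$ for every $t\in[0,T]$ and $\mu_t=\mu_{\bar\chi(t)}$ for almost every $t\in[0,T]$.

The last assertion remains true if $\bar\chi$ is only assumed to be a varifold solution which, at every time $t<T$, is a regular cluster and satisfies the energy equality $E[\bar\chi(t)]=\bar E_*(t)$, with $\bar E_*$ defined as in \eqref{dissipation}.\end{theorem}

By a \emph{partition} we mean a family $\chi=(\chi_i)$ of indicator functions of sets $\Omega_i\subset\R^3$ of finite perimeter, with $\sum_i\chi_i=1$ and $|\Omega_i|<\infty$ for $i<P$. We write
\[
\Gamma_{ij}=\partial^*\Omega_i\cap\partial^*\Omega_j,\qquad
\mu_\chi=\sum_{i<j}\sigma_{ij}\mathcal H^2|_{\Gamma_{ij}},\qquad E[\chi]=\mu_\chi(\R^3).
\]

\begin{definition}[Varifold solution]\label{DefVarifold}
A measurable family of partitions $\chi(t)$ and $2$-rectifiable measures $\mu_t$ is a varifold solution with initial data $\chi^0$ if there is a vector field $\Hv\in L^2(\mathrm d\mu_t\dd t)$ with the following properties.
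\begin{itemize}
\item[i)] For almost every $t$ we have $\mu_t\ge\mu_{\chi(t)}$, the field $\Hv$ is orthogonal to the tangent planes of $\mu_t$, and the tangential divergence satisfies
\begin{equation}\label{firstvar}
\int\dv_{\mu_t}X+\Hv\cdot X\dd\mu_t=0\qquad\text{for all }X\in C^1_c(\R^3;\R^3).
\end{equation}
\item[ii)] For all $i$, all $t$, and all $h\in C^1_c(\R^3\times[0,T])$,
\begin{equation}\label{transport}
\int\chi_i(t)h(t)-\chi^0_ih(0)\dx=\int_0^t\bigg(\int\chi_i\partial_th\dx+\sum_{j\ne i}\int_{\Gamma_{ij}}h\,\Hv\cdot n_{ij}\dH\bigg)\dd s.
\end{equation}
\item[iii)] For almost every $t$,
\begin{equation}\label{dissipation}
\mu_t(\R^3)\le E_*(t):=E[\chi^0]-\int_0^t\int|\Hv|^2\dd\mu_s\dd s.
\end{equation}
\end{itemize}
\end{definition}

Conditions i)--iii) and the Cauchy--Schwarz inequality give
\begin{equation}\label{holder}
\|\chi(t)-\chi(s)\|_{L^1}\le CE[\chi^0]\,|t-s|^{1/2}.
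\end{equation}

\begin{remark}
The BV solutions of \cite{FHLS} correspond to the case $\mu_t=\mu_{\chi(t)}$. For $\sigma_{ij}=1$, the global Brakke flows of \cite{ST} satisfy Definition~\ref{DefVarifold}, the orthogonality of $\Hv$ being Brakke's perpendicularity theorem \cite{Brakke}. When started from a regular cluster, these flows are therefore unique and classical on an initial time interval.
\end{remark}

To define regular clusters we first describe their tangent cones. Let $I\subset\{1,\dots,P\}$ have two, three, or four elements. Project all points $q_i$ orthogonally onto the affine hull of $\{q_i\}_{i\in I}$, embed this hull isometrically into $\R^3$, and call the images $q_i^I$. For $i\neq j$, set $e_{ij}=(q_i^I-q_j^I)/\sigma_{ij}$. By affine independence,
\begin{equation}\label{absent}
|e_{ij}|=1\quad\text{if }i,j\in I,\qquad|e_{ij}|<1\quad\text{otherwise.}
\end{equation}
The associated \emph{model cone} is the partition into the sets
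\[
K_i=\{x\in\R^3:\ x\cdot e_{ij}<0\text{ for all }j\in I\setminus\{i\}\},\qquad i\in I,
\]
with $K_i=\emptyset$ for $i\notin I$. Its faces $K_{ij}=\overline{K_i}\cap\overline{K_j}$ have normals $e_{ij}$ and satisfy \eqref{Herring} along the edges. If $|I|=4$, there are six faces, four edges, and a vertex at the origin. Each face is then a sector of angle less than $\pi$. With $\theta_*$ the largest such angle over all $I$, we put
\begin{equation}\label{alphastar}
\alpha_*=\min\{1,\pi/\theta_*-1\}\qquad(\alpha_*=1\text{ if }P\le3).
\end{equation}

\begin{definition}[Regular cluster]\label{DefCluster}
Disjoint open sets $O_1,\dots,O_P$, all but the last bounded, form a \emph{smooth partition} if every point of $\Sigma=\R^3\setminus\bigcup_iO_i$ is the center $\kappa(0)$ of a chart. Here a \emph{chart} is a smooth diffeomorphism $\kappa$, defined near a closed ball $\overline{\Ball_\delta}$, under which each $O_i$ corresponds to the set $K_i$ of a model cone.

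A partition is a \emph{regular cluster of class $C^{1,\alpha}$} if it satisfies \eqref{Herring} and is the image of a smooth partition under a $C^{1,\alpha}$ diffeomorphism $\Phi_0$ of $\R^3$ which is the identity outside a ball.
\end{definition}

No angle condition is imposed on $\Sigma$. Throughout the paper we write
\[
\ell=\sqrt t,\qquad\varrho(y,t)=\min\{\ell,\ \text{distance from $y$ to the set of vertices}\},\qquad Z=t\partial_t.
\]
The same notation is used for model cones. In the absence of vertices, $\varrho=\ell$.

\begin{definition}[Strong solution]\label{DefStrong}
Let $\alpha\in(0,1)$ and let $(O_i)$ be a smooth partition. Let $\Phi_t$, $0\le t\le T$, be diffeomorphisms of $\R^3$ which equal the identity outside a fixed ball, are bounded in $C^{1,\alpha}$, and depend continuously on $t$ in $C^1$. Assume that the following derivatives are continuous on $\{\varrho>0\}$ and satisfy
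\begin{equation}\label{boundsPhi}
\begin{aligned}
|Z^m\Phi|+\ell|\nabla Z^m\Phi|&\le C\ell^{1+\alpha}&&\text{for }m=1,2,\\
|\nabla^kZ^m\Phi|&\le C\varrho^{1+\alpha-k}&&\text{for }k=2,3\text{ and }m=0,1.
\end{aligned}
\end{equation}
The partitions $\bar\chi(t)$ into the sets $\Phi_t(O_i)$ form a \emph{strong solution} if \eqref{Herring} holds for $t\ge0$ and \eqref{motion} holds for $t>0$ away from the vertices.
\end{definition}

Thus for $t>0$ the interfaces are of class $C^3$ up to the triple lines, except at the quadruple junctions. The velocity field $B=\partial_t\Phi_t\circ\Phi_t^{-1}$ is of class $C^1_c$ in space, and
\begin{equation}\label{boundsB}
|B|\le C\ell^{\alpha-1},\qquad|\nabla B|\le C\ell^{\alpha-2}.
\end{equation}

\begin{remark}\label{RemConsistent}
A strong solution is a varifold solution with energy equality. Indeed, its mean curvature is bounded by $|B|$. The divergence theorem on each face, with small balls around the vertices removed, gives \eqref{firstvar}, since the contributions of the edges cancel by \eqref{Herring}. Choosing $X=B$ yields $\frac{\mathrm d}{\mathrm dt}E[\bar\chi]=-\int|\Hv|^2\dd\mu_{\bar\chi}$, and \eqref{transport} is the transport theorem.
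\end{remark}

We regard a function of the reference point $y$ also as a function of $x=\Phi_t(y)$. The time derivative at fixed $y$ is then $D_t=\partial_t+B\cdot\nabla$, so that $Z=tD_t$. The proof of Theorem~\ref{ThmUniqueness} rests on the following inequality.

\begin{proposition}[Relative entropy inequality]\label{PropREI}
Let $\bar\chi$ and $(\chi,\mu)$ be as in the first part of Theorem~\ref{ThmUniqueness}. Let $\xi_i$ be the vector fields \eqref{Defxi}, defined for $0<t\le T_0$. For $M\ge1$, set
\begin{gather*}
\xi_{ij}=\frac{\xi_i-\xi_j}{\sigma_{ij}},\qquad\vartheta_i=\min\{\dist(y,O_i),\varrho\},\qquad\Lambda=M\ell^{\alpha-2},\\
p_i=\dv\xi_i+B\cdot\xi_i,\qquad\hat p_i=p_i-\sum_j\bar\chi_jp_j.
\end{gather*}
Then the relative entropy
\begin{equation}\label{DefE}
\cE(t)=E_*(t)-E[\bar\chi(t)]+\sum_i\int(\chi_i-\bar\chi_i)(B\cdot\xi_i+\Lambda\vartheta_i)\dx
\end{equation}
is locally absolutely continuous on $(0,T_0]$, and for almost every $t$
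\[
\frac{\mathrm d\cE}{\mathrm dt}+\frac12\sum_{i<j}\sigma_{ij}\int_{\Gamma_{ij}}|(\Hv-B)\cdot n_{ij}|^2\dH\le\cR_{diss}+\cR_{mult}+\cR_{tilt}+\cR_{vol}.
\]
Here, with $n=n_{ij}$ on $\Gamma_{ij}$,
\begin{align*}
\cR_{diss}&=\frac12\sum_{i<j}\sigma_{ij}\int_{\Gamma_{ij}}\Big|B\cdot(\xi_{ij}-n)+\Lambda\frac{\vartheta_i-\vartheta_j}{\sigma_{ij}}\Big|^2\dH,\\
\cR_{mult}&=\int\tfrac14|B|^2+2|\nabla B|\dd(\mu_t-\mu_{\chi(t)}),\\
\cR_{tilt}&=\sum_{i<j}\sigma_{ij}\int_{\Gamma_{ij}}(1-\xi_{ij}\cdot n)\dv B-n\cdot\nabla B\,(n-\xi_{ij})-n\cdot D_t\xi_{ij}\dH,\\
\cR_{vol}&=\sum_i\int\chi_i\,(D_t+\dv B)(\hat p_i+\Lambda\vartheta_i)\dx.
\end{align*}
\end{proposition}

\subsection*{Notation}
The matrix $\nabla B$ has entries $(\nabla B)_{kl}=\partial_lB_k$. Along an edge with phases $i,j,k$, the symbol $\cyc$ denotes summation over the pairs $ij,jk,ki$. We fix a smooth cutoff $\omega\colon[0,\infty)\to[0,1]$ with $\omega=1$ on $[0,1]$ and $\omega=0$ on $[2,\infty)$. The \emph{$C^s$ norm at scale $\rho$} of a function $f(x,t)$ is the parabolic H\"older norm $C^{s,s/2}$ of $f(\rho\,\cdot,\rho^2\,\cdot)$. On a union of faces or edges, norms are taken on each of them separately. We use the Gauss--Green formula on sets of finite perimeter for continuous compactly supported fields with divergence in $L^1$; this case follows by mollification.

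\section{Outline of the strategy}

\subsection{The relative entropy}
The fields $\xi_{ij}$ will satisfy $|\xi_{ij}|\le1$ and agree with the normals on the interfaces of the strong solution. As in \cite{FH,FHLS}, the quantities to be controlled are a tilt excess, which includes the excess mass, and a weighted volume error:
\[
\cT=E_*-E[\chi]+\sum_{i<j}\sigma_{ij}\int_{\Gamma_{ij}}1-\xi_{ij}\cdot n_{ij}\dH,\qquad\cV=\sum_i\int\chi_i\vartheta_i\dx.
\]
The Gauss--Green formula gives
\begin{equation}\label{calibrated}
\cT=E_*-\sum_i\int\chi_i\dv\xi_i\dx,\qquad E[\bar\chi]=\sum_i\int\bar\chi_i\dv\xi_i\dx.
\end{equation}
To differentiate $\cT$ one would test \eqref{transport} with $\dv\xi_i$, which here is neither bounded nor continuous. On the interfaces of the strong solution, however, $\dv\xi_{ij}=-B\cdot\xi_{ij}$. We therefore test with the bounded and continuous function $B\cdot\xi_i$ instead. This leads to \eqref{DefE}, and by \eqref{calibrated} and $\sum_i\chi_i=1$,
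\begin{equation}\label{Esplit}
\cE=\cT+\Lambda\cV+\sum_i\int\chi_i\hat p_i\dx.
\end{equation}

\subsection{Error control at a quadruple junction}
The last term in \eqref{Esplit} and the terms $\cR_{tilt}$ and $\cR_{vol}$ carry the singular weight $\varrho^{\alpha-2}$. If the interfaces of $\chi$ were graphs over those of $\bar\chi$, a two-dimensional Hardy inequality would control them. For general partitions we use a monotonicity property of the model cone: if all normals of $\Omega_i$ are among the vectors $e_{ik}$, then $\chi_i$ is nondecreasing in every direction belonging to $\overline{K_i}$. Hence an error near the vertex either costs tilt or persists along a whole face, where the weight is harmless.

The factor $\Lambda$ decreases in time. Its derivative absorbs the terms in the relative entropy inequality which are not integrable at $t=0$.

\subsection{The construction of strong solutions}
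We look for $\Phi$ as a perturbation of the mollification of $\Phi_0$ at scale $\sqrt t$. On the cone with four phases, the only homogeneous Jacobi fields of degree in $[0,1+\alpha_*)$ are translations and rotations. This gives a $C^{1,\alpha}$ expansion at the vertex for the linearized problem. Because of the rotations, the boundary data must satisfy three linear relations at the vertex. The defect in \eqref{Herring} satisfies them automatically, as it is a coboundary.

\section{The model cones}

Fix a model cone. Along an edge with unit tangent $\tau$, let $\nu_{ij}$ be the conormal pointing into $K_{ij}$. For the pairs $ij,jk,ki$ we have $\tau\times e_{ij}=\pm\nu_{ij}$ with a common sign. Thus $\cyc\sigma_{ij}e_{ij}=0$ and $\cyc\sigma_{ij}\nu_{ij}=0$. Up to a factor, these are the only linear relations within either triple. Since $K_i$ is an orthant in suitable linear coordinates, the distances $d_i$ and $d_{ij}$ to $K_i$ and $K_{ij}$ satisfy
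\begin{equation}\label{distances}
d_i(x)\simeq\sum_{j\in I\setminus\{i\}}(x\cdot e_{ij})_+,\qquad d_{ij}\le C(d_i+d_j)\qquad\text{for }i,j\in I.
\end{equation}

\subsection{The linearized angle condition}
A family of functions $u_{ij}=-u_{ji}$ on the faces is called \emph{compatible} if $\cyc\sigma_{ij}u_{ij}=0$ on every edge. An example is the family $e\cdot W=(e_{ij}\cdot W)$ of normal components of a vector field $W$. For compatible $u$ we define on each edge
\[
\cB u=\cyc\sigma_{ij}\nabla^{\tan}u_{ij}=\cyc\sigma_{ij}(\partial_\nu u_{ij})\nu_{ij}\in\tau^\perp.
\]
Prescribing $\cB u$ is the same as prescribing the differences of the three conormal derivatives. Since $\cyc\sigma_{ij}\nabla W^Te_{ij}=0$, we have
\begin{equation}\label{BW}
\cB(e\cdot W)=-\cyc\sigma_{ij}(e_{ij}\cdot\nabla We_{ij})\,e_{ij}.
\end{equation}
Consider a family of vectors $g_{ijk}$, alternating in the indices and orthogonal to the respective edges. We call it \emph{closed} at a vertex with phases $i,j,k,l$ if $g_{jkl}-g_{ikl}+g_{ijl}-g_{ijk}=0$ there.

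\begin{lemma}\label{LemAlgebra}
Let $|I|=4$. An affine field $A$ satisfies $e\cdot A=0$ only if it is a multiple of $x$. The map $A\mapsto\cB(e\cdot A)$ sends the divergence-free linear fields onto the space of closed families.
\end{lemma}

\begin{proof}
If $e\cdot A=0$, then $A(0)=0$ and the four edges are eigenvectors of $\nabla A$. Any three of them are linearly independent, so $\nabla A$ is a multiple of $\Id$.

The family \eqref{BW} is closed, because each pair occurs twice in the alternating sum, with opposite signs. It vanishes exactly when the six numbers $e_{ij}\cdot\nabla Ae_{ij}$ agree. The tensors $e_{ij}\otimes e_{ij}$ form a basis of the symmetric matrices, so for trace-free $\nabla A$ this means that $\nabla A$ is skew. The range thus has dimension $8-3=5$. The closed families also form a space of dimension $4\cdot2-3=5$.
\end{proof}

For $|I|=4$, let $L$ be the intersection of the faces with the unit sphere. It consists of six arcs and four nodes, and we give the arc $ij$ the weight $\sigma_{ij}$. We consider the self-adjoint operator on $L^2(L)$ associated with the form $\sum_{i<j}\sigma_{ij}\int|u_{ij}'|^2$ on compatible $H^1$ families.

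\begin{lemma}\label{LemSpectrum}
The eigenvalues of this operator below $(\pi/\theta_*)^2$ are $0$ and $1$. The eigenspaces consist of the families $e\cdot a$ and $e\cdot(a\times x)$, $a\in\R^3$, respectively.
\end{lemma}

\begin{proof}
An element of the kernel is constant on each arc. By compatibility, $\sigma_{ij}u_{ij}=c_i-c_j$ for some numbers $c_i$, and so $u=e\cdot a$.

Let $-u''=\lambda^2u$ with $\lambda>0$. The natural boundary condition says that the three conormal derivatives agree at each node. Hence the function $v=(x\times e_{ij})\cdot\nabla u_{ij}$, which does not depend on the order of $i$ and $j$, is continuous on $L$. It satisfies $-v''=\lambda^2v$, and at the nodes
\[
\cyc\sigma_{ij}\partial_\nu v=\mp\lambda^2\cyc\sigma_{ij}u_{ij}=0.
\]
So $u\mapsto v$ embeds our eigenspace into the corresponding eigenspace of the same form on \emph{continuous} functions.

For the latter problem, the constants have eigenvalue $0$ and the three coordinate functions have eigenvalue $1$. The functions vanishing at the nodes form a subspace of codimension four, on which the Rayleigh quotient is at least $(\pi/\theta_*)^2$. By the min-max principle there is no further eigenvalue below this number. Finally, by \eqref{BW} and Lemma~\ref{LemAlgebra} the families $e\cdot(a\times x)$ form a three-dimensional space of eigenfunctions with $\lambda=1$.
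\end{proof}

\begin{remark}\label{RemSingular}
For equal surface tensions, all arcs have length $\theta_*=\arccos(-\frac13)$. Let $v=\sin(\pi s/\theta_*)$ along a cycle of four arcs with arclength $s$, and let $v=0$ on the other two arcs. Then $u_{ij}=(x\times e_{ij})\cdot\nabla v$ is an eigenfunction with $\lambda=\pi/\theta_*$. Its $\lambda$-homogeneous extension is a Jacobi field with unbounded second derivatives.
\end{remark}

\subsection{From normal components to vector fields}
For $|I|=4$, we fix a smooth $0$-homogeneous partition of unity
\begin{equation}\label{conical}
1=\sum_\tau\psi_\tau+\sum_{i<j}\psi_{ij}+\psi_0\qquad\text{on }\R^3\setminus\{0\}.
\end{equation}
Here $\psi_\tau$ is supported in a thin cone around the edge with tangent $\tau$ and equals one near that edge. The function $\psi_{ij}$ is supported in a much thinner conical neighborhood of an interior subsector of $K_{ij}$, and $\psi_0$ vanishes near the faces.

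\begin{lemma}\label{LemExtension}
There is a linear operator $\cJ$, acting only on the space variable, which maps compatible families to vector fields such that $e\cdot\cJ u=u$.

If $|I|<4$, it is bounded for the $C^{7/2}$ norm at scale $\rho$, uniformly in $\rho$. If $|I|=4$ and $r\ge\rho$, this norm of $\cJ u$ on $\{r/2\le|x|\le2r\}$ is at most $C$ times the same norm of $u$ on $\{r/4\le|x|\le4r\}$. Moreover, if $|I|=4$ then $\cJ(e\cdot A)=A$ for all divergence-free affine fields $A$.
\end{lemma}

\begin{proof}
If $|I|=2$, extend $u_{ij}e_{ij}$ constantly in the normal direction.

If $|I|=3$, number the faces cyclically by $1,2,3$. Extend each $u_a$ to the plane of its face by a higher-order reflection preserving $C^4$, and let $\pi_a$ be the orthogonal projection onto this plane. Define $Y'$ by $\tau\cdot Y'=0$ and $e_a\cdot Y'=u_a\circ\pi_a$ for $a=1,2$. The function $u'=u_3-e_3\cdot Y'$ on the third plane vanishes on the edge, by compatibility. With $\pi'$ the projection onto the third plane along $\nu_2$, set
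\[
\cJ u=Y'+(u'\circ\pi')\frac{\nu_1}{e_3\cdot\nu_1}.
\]
The last term is tangential on the first face, vanishes on the second, and has normal component $u'$ on the third.

If $|I|=4$, let $\cJ'$ be the sum of the preceding operators for the edges and faces, multiplied by $\psi_\tau$ and $\psi_{ij}$. It commutes with dilations and has all the asserted properties except the last. Choose a basis $(A_l)$ of the divergence-free affine fields consisting of constant and linear fields. By Lemma~\ref{LemAlgebra}, the families $e\cdot A_l$ are linearly independent on $L$. Hence there are finite combinations $c_l$ of point evaluations on $L$ with $c_l(e\cdot A_k)=\delta_{kl}$. Define
\[
\cJ u(x)=\cJ'u(x)+\sum_lc_l\big(u(|x|\,\cdot)\big)\,\big(A_l-\cJ'(e\cdot A_l)\big)\Big(\frac x{|x|}\Big).
\]
The added terms have no normal components and obey the same bound. By homogeneity, $\cJ(e\cdot A_k)=A_k$.
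\end{proof}

\section{Existence of strong solutions}

In this section $0<\alpha<\alpha_*$ and $T\le1$.

\subsection{Weighted H\"older spaces}
Given $(x,t)$ with $\varrho=\varrho(x,t)>0$, let $Q=\Ball_{\varrho/2}(x)\times(t-\varrho^2/4,t]$, and let $\|\cdot\|_{s,Q}$ be the $C^s$ norm on $Q$ at scale $\varrho$. For $k=0,1,2$, we set
\[
|f|_k=\sup_{(x,t)}\bigg(\sum_{j<k}\ell^{j+1-k-\alpha}|\nabla^jf(x,t)|+\varrho^{1-k-\alpha}\inf_p\|f-p\|_{k+3/2,Q}\bigg).
\]
The infimum is over polynomials in $x$ of degree less than $k$, so that $p=0$ if $k=0$. Let $X^k$ be the Banach space with norm $\|f\|_k=\sum_{m=0}^2|Z^mf|_k$.

The following properties are consequences of the product rule, the chain rule, and the inequality $\varrho\le\ell\le\sqrt T$. All constants are independent of $T$.
\begin{itemize}
\item[(P1)] The maps $\nabla\colon X^k\to X^{k-1}$ and $\partial_t\colon X^2\to X^0$ are bounded, and the inclusion $X^k\subset X^{k-1}$ has norm at most $C\sqrt T$. An element of $X^1$ satisfies $|f|\le C\ell^\alpha$ and $|\nabla f|\le C\varrho^{\alpha-1}$. It is therefore uniformly $C^\alpha$ in space, up to the vertices.
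\item[(P2)] Call a bounded function $b$ \emph{slowly varying} if $|Zb|+|Z^2b|\le C'\ell^\alpha$ and $\inf_{c\in\R}\|Z^mb-c\|_{5/2,Q}\le C'\varrho^\alpha$ for $m\le2$. Multiplication by $b$ has norm at most $C\sup|b|+CC'T^{\alpha/2}$ on $X^0$ and $X^1$. Elements of $X^1$ are slowly varying, and so are smooth functions of $x$ and of finitely many slowly varying functions.
\item[(P3)] Multiplication by a fixed smooth cutoff and composition with a fixed smooth change of variables have norm at most $C+o(1)$ on $X^k$ as $T\to0$. Here $C$ depends only on the supremum of the cutoff or on the bi-Lipschitz constant.
\end{itemize}
The data space $\mathbb D$ consists of the pairs $(f,g)$ such that $f_{ij}=-f_{ji}$ belongs to $X^0$ on the faces, and $g_{ijk}$ belongs to $X^1$ on the edges, is alternating and orthogonal to the edges, and is closed at every vertex.

\subsection{The linear problem on a model cone}

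\begin{proposition}\label{PropLinear}
For each model cone there is a linear operator $S\colon\mathbb D\to X^2(\R^3;\R^3)$, bounded independently of $T$, such that $u=e\cdot S(f,g)$ solves
\begin{equation}\label{linear}
\partial_tu-\Delta u=f\quad\text{on the faces},\qquad\cB u=g\quad\text{on the edges.}
\end{equation}
\end{proposition}

\begin{proof}
In Steps 1--4 we assume that $|f|_0+|g|_1\le1$ and that the data have bounded support. We construct a compatible solution with $|\cJ u|_2\le C$, where $C$ does not depend on the support.

\emph{Step 1: Removal of the boundary data.} Suppose first that $|I|=4$. By Lemma~\ref{LemAlgebra}, the map $A\mapsto\cB(e\cdot A)$ has a linear right inverse on the closed families. Extend it linearly to all families. Applying it to the values of $g(\cdot,t)$ at the four points at distance $r$ from the vertex gives a trace-free matrix $\mathsf A(r,t)$. Set
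\[
w^1=\omega(|x|/\ell)\,e\cdot\mathsf A(|x|,t)x.
\]
If $|I|<4$, set $w^1=0$. Since $\partial_\nu|x|=0$ on the edges, no derivative of $\mathsf A$ enters $\cB w^1$. The remainder $g'=g-\cB w^1$ vanishes at the vertex. With $s$ the arclength on the edge, it follows that
\[
|\partial_s^k\partial_t^mg'|\le C\varrho^{\alpha-k-2m}\qquad\text{for }0\le k+2m\le2.
\]

Write $g'=\cyc\sigma_{ij}b_{ij}\nu_{ij}$ with $b_{ij}$ linear in $g'$. On each adjacent face, use coordinates $s\tau+y\nu_{ij}$ and consider the function $y\,\omega(y/(c\tilde\varrho))\,b_{ij}(s,t)$. Here $c$ is small, and $\tilde\varrho=\ell$ if $|I|=3$. If $|I|=4$, we take $\tilde\varrho=(s^{-2}+t^{-1})^{-1/2}$ and extend the function by zero to $s\le0$. Let $w^2$ be the sum of these functions over the edges. It vanishes on every edge, and $|w^2|\le C\varrho^{1+\alpha}$. Thus $w=w^1+w^2$ is compatible and satisfies
\[
\cB w=g,\qquad|w|\le C\ell^{1+\alpha},\qquad|\partial_tw|+|\nabla^2w|\le C\varrho^{\alpha-1}.
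\]

\emph{Step 2: The estimate at scale $\ell$.} The function $f'=f-(\partial_t-\Delta)w$ has bounded support and satisfies $|f'|\le C\varrho^{\alpha-1}$, so it is square integrable in space and time. Let $v$ be the variational solution with right-hand side $f'$ and $v(0)=0$, for the form $\sum_{i<j}\sigma_{ij}\int|\nabla v_{ij}|^2$ on compatible $H^1$ families. Then $u=v+w$ is a weak solution of \eqref{linear}.

Fix $x_0$ and $t_0=\ell_0^2$, and let $\psi=\exp(-|x-x_0|/\ell_0)$. Testing with $\psi^2v$ gives, for $t\le t_0$,
\begin{equation}\label{weighted}
\frac{\mathrm d}{\mathrm dt}\|\psi v\|_{L^2}\le\ell_0^{-2}\|\psi v\|_{L^2}+\|\psi f'\|_{L^2}.
\end{equation}
As $\|\psi f'\|_{L^2}\le C\ell_0t^{(\alpha-1)/2}$, we obtain $\|\psi v\|_{L^2}\le C\ell_0^{2+\alpha}$. So for $t\le t_0$, the root mean square of $u$ over any ball of radius $\ell_0$ centered on the faces is at most $C\ell_0^{1+\alpha}$.

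\emph{Step 3: The expansion at the vertex.} Let $|I|=4$. We claim that for each $t_0$ there is a divergence-free affine field $A$ such that
\begin{equation}\label{expansion}
\begin{gathered}
|A(0)|+\ell_0|\nabla A|\le C\ell_0^{1+\alpha},\qquad\cB(e\cdot A)=g(0,t_0),\\
\|(u-e\cdot A)(r\,\cdot,t)\|_{L^2(L)}\le C\big(r+\sqrt{t_0-t}\big)^{1+\alpha}\quad\text{for }r>0,\ \tfrac{t_0}2\le t\le t_0.
\end{gathered}
\end{equation}
Expand $v(r\,\cdot,t)$ in eigenfunctions on $L$. In polar coordinates, this decomposition diagonalizes the form.

Let $v^\perp$ be the part with eigenvalues at least $\lambda_*^2$, where $\lambda_*=\pi/\theta_*$. Regard $U(r,t)=\|v^\perp(r\,\cdot,t)\|_{L^2(L)}$ as a radial function on $\R^2$. Test the equation with $\varphi v^\perp/U$, where $\varphi$ is radial and $0\le\varphi\le U$. Since $|\partial_rU|\le\|\partial_rv^\perp\|_{L^2(L)}$, we obtain the weak form of
\[
(\partial_t-\Delta+\lambda_*^2r^{-2})U\le C\varrho^{\alpha-1}.
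\]
On the other hand, $(\partial_t-\Delta+\lambda_*^2r^{-2})\varrho^{1+\alpha}\ge c\varrho^{\alpha-1}$. For $r<\ell$ this holds because $\lambda_*>1+\alpha$, for $r>\ell$ it comes from the time derivative, and the kink at $r=\ell$ contributes a positive measure. The choice $\varphi=(U-C\varrho^{1+\alpha})_+$ with $C$ large therefore yields $U\le C\varrho^{1+\alpha}$.

By Lemma~\ref{LemSpectrum}, only coefficients $v_0(r,t)$ for the eigenvalue $0$ and $v_1(r,t)$ for the eigenvalue $1$ remain. The functions $v_0$ and $v_1\cos\theta$ solve the heat equation on $\R^2$ with zero initial data. Their right-hand sides, extended by zero to $t<0$, have average modulus at most $C\rho^{\alpha-1}$ on every parabolic cylinder of radius $\rho$. The Morrey estimate for heat potentials then bounds both functions in $C^{1+\alpha,(1+\alpha)/2}(\R^2\times(-\infty,T])$. Hence, up to errors of the size allowed in \eqref{expansion}, we have $v_0=a_0$ and $v_1=a_1r$, with constants satisfying $|a_0|+\ell_0|a_1|\le C\ell_0^{1+\alpha}$. These terms are the normal components of a translation and an infinitesimal rotation, on which $\cB$ vanishes.

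Finally, with $\rho=r+\sqrt{t_0-t}$, passing through the points $(\rho,t)$ and $(\rho,t_0)$ shows that $|\mathsf A(r,t)-\mathsf A(0,t_0)|\le C\rho^\alpha$. So $w$ equals $e\cdot\mathsf A(0,t_0)x$ up to an admissible error. This proves \eqref{expansion}.

\emph{Step 4: Local regularity.} Near a point of an edge other than the vertex, identify the three faces with one half-plane. Then $\cyc\sigma_{ij}u_{ij}$ solves the heat equation with zero Dirichlet data. The differences $u_{ij}-u_{jk}$ solve the heat equation with Neumann data which are linear in $g$. The local Schauder theory for these scalar problems \cite[Chapters III and IV]{LSU} shows that $u$ is of class $C^{7/2}$ on $\{\varrho>0\}$. It bounds this norm by the $C^{3/2}$ norm of $f$, the $C^{5/2}$ norm of $g$, and the $L^2$ norm of $u$ on a slightly larger cylinder.

Fix $(x_0,t_0)$ and apply these estimates at scale $\rho=\varrho(x_0,t_0)$ to $u-e\cdot A$. If $\rho=\ell_0$, take $A=0$ and use Step 2. Otherwise take $A$ from Step 3. In both cases the boundary data $g-\cB(e\cdot A)$ are of size $C\rho^\alpha$ on the region required in Lemma~\ref{LemExtension}. That lemma gives $\|\cJ u-A\|_{7/2,Q}\le C\rho^{1+\alpha}$. Together with the bound on $A$, this means $|\cJ u|_2\le C$.

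\emph{Step 5: General data and time derivatives.} We remove the assumption on the support by cutting off the data at large radii and applying the Arzel\`a--Ascoli theorem. By \eqref{weighted}, a compatible solution with $|\cJ u|_2<\infty$ is unique. Thus $S(f,g)=\cJ u$ is well defined and linear.

For $\frac12<\lambda<1$, write $u^\lambda(x,t)=u(x,\lambda t)$. Then $u^\lambda-u$ is the solution with data
\[
\big(f^\lambda-f+(\lambda-1)(\partial_tu)^\lambda,\ g^\lambda-g\big).
\]
Divide by $\log\lambda$ and let $\lambda\to1$. The estimate already proved shows that $|\cJ Zu|_2<\infty$ and that $Zu$ is the solution with data $(Zf+\partial_tu,Zg)$. Repeating this once gives $\|\cJ u\|_2\le C(\|f\|_0+\|g\|_1)$.
\end{proof}

\subsection{The nonlinear problem}
Let a regular cluster be given by $(O_i)$ and $\Phi_0$. We call $\kappa$ an \emph{$\varepsilon$-chart} if $|\nabla(\Phi_0\circ\kappa)-\Id|\le\varepsilon$.

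Every point of $\Sigma$ is the center of an $\varepsilon$-chart. Indeed, by \eqref{Herring} the vectors $\sigma_{ij}n_{ij}$ at its image are the edge vectors of a simplex congruent to $(q_i)_{i\in I}$. The tangent cone of the cluster is therefore itself a model cone. It suffices to compose a given chart with the inverse of $\nabla(\Phi_0\circ\kappa)(0)$ and to shrink the ball. For $\varepsilon\le\frac12$, the bi-Lipschitz constants of $\varepsilon$-charts are bounded in terms of $\Phi_0$ alone.

\begin{proof}[Proof of Theorem~\ref{ThmExistence}]
\emph{Step 1: The equation.} Let $\Psi_t$ be the mollification of $\Phi_0$ at scale $\ell$ with an even, compactly supported kernel. Then $|\nabla^kZ^m\Psi|\le C\ell^{1+\alpha-k}$ whenever $k\ge2$ or $m\ge1$. For $Y$ in a bounded subset of $X^2$ and small $T$, set $\Phi=\Psi+Y$ and define $\cN(Y)=(f,g)$ on $\Sigma$ by
\[
f_{ij}=(\partial_t\Phi-\Hv)\cdot n_{ij},\qquad g_{ijk}=-\nabla\Phi^T\cyc\sigma_{ij}n_{ij}.
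\]
Here $\Hv$ and $n_{ij}$ refer to $\Phi_t(\Sigma)$. The system \eqref{MCF} is equivalent to $\cN(Y)=0$. The vector $g_{ijk}$ is orthogonal to its edge, and $g$ is closed at the vertices because $\nabla\Phi$ is continuous there.

We pull back data by $\kappa^*(f,g)=(f\circ\kappa,\nabla\kappa^Tg\circ\kappa)$. With $\phi=\Phi\circ\kappa$ and
\begin{equation}\label{DefN}
N_{ij}=\frac{\nabla\phi^{-T}e_{ij}}{|\nabla\phi^{-T}e_{ij}|},
\end{equation}
we have
\begin{equation}\label{Nchart}
\kappa^*\cN(Y)=\bigg(N_{ij}\cdot\big(\partial_t\phi-G_{ij}:\nabla^2\phi\big),\ -\cyc\frac{\sigma_{ij}e_{ij}}{|\nabla\phi^{-T}e_{ij}|}\bigg).
\end{equation}
The inverse metric $G_{ij}$ of the face is a smooth function of $\nabla\phi$, and it equals $\Id-e_{ij}\otimes e_{ij}$ when $\nabla\phi=\Id$.

The bounds on $\Psi$ give $\|\cN(0)\|_{\mathbb D}\le C_0$ with $C_0$ independent of $T$. Here we use that the second component of $\cN(0)$ vanishes at $t=0$ by \eqref{Herring}, so that it is $O(\ell^\alpha)$. By (P2), $\cN$ takes values in $\mathbb D$.

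\emph{Step 2: An approximate right inverse.} Cover $\Sigma$ by finitely many $\varepsilon$-charts $\kappa_a$. Shrink their images to open sets $U_a$ which still cover $\Sigma$ and of which at most four meet at any point. Choose $\eta_a,\tilde\eta_a\in C_c^\infty(U_a;[0,1])$ with $\sum_a\eta_a=1$ on $\Sigma$ and $\tilde\eta_a\eta_a=\eta_a$. For $F\in\mathbb D$, set
\[
W_a=\tilde\eta_a\,\big(S_a\kappa_a^*(\eta_aF)\big)\circ\kappa_a^{-1},\qquad\cS F=\sum_aW_a,
\]
with $S_a$ from Proposition~\ref{PropLinear}.

For the rest of the proof, $C$ is independent of $\varepsilon$, and $o(1)$ refers to $T\to0$ for a fixed cover. For small $T$, every cylinder $Q$ meets at most four of the supports, and in each chart the weights $\varrho$ of $\Sigma$ and of the model cone are comparable. Hence $\|\cS\|\le C+o(1)$ by (P3).

We claim that, uniformly for $Y$ in a bounded subset of $X^2$,
\begin{equation}\label{parametrix}
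\|D\cN(Y)\cS-\Id\|_{\mathbb D\to\mathbb D}\le C\varepsilon+o(1).
\end{equation}
Linearize \eqref{Nchart} in the direction $W=W_a\circ\kappa_a$. The terms containing $\nabla W$ in the first component are products of elements of $X^0$ and $X^1$ with slowly varying functions. They are $o(1)\|W\|_2$ by (P2). The other terms are $\partial_tW$ and $\nabla^2W$ in the first component and $\nabla W$ in the second, with slowly varying coefficients. Since $|\nabla\phi-\Id|\le\varepsilon+o(1)$, freezing these coefficients at $\nabla\phi=\Id$ costs $(C\varepsilon+o(1))\|W\|_2$.

By \eqref{BW}, the frozen operator is $\big((\partial_t-\Delta)(e\cdot W),\cB(e\cdot W)\big)$. It equals $\kappa_a^*(\eta_aF)$ up to commutators with $\tilde\eta_a$, which are $o(1)\|F\|_{\mathbb D}$ by (P1). Summing over $a$ proves \eqref{parametrix}.

\emph{Step 3: Conclusion.} Choose first $\varepsilon$ and then $T$ so small that the right-hand side of \eqref{parametrix} is at most $\frac12$ for all $Y=\cS F$ with $\|F\|_{\mathbb D}\le2C_0$. Then $F\mapsto F-\cN(\cS F)$ is a contraction of this ball into itself. Its fixed point satisfies $\cN(\cS F)=0$.

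The map $\Phi=\Psi+\cS F$ satisfies \eqref{boundsPhi}, is bounded in $C^{1,\alpha}$, and equals the identity outside a fixed ball. As $\|\Phi_t-\Phi_0\|_{C^1}\le C\ell^\alpha$, each $\Phi_t$ is a diffeomorphism if $T$ is small.
\end{proof}

\section{Extension of the normals and coercivity of the relative entropy}

We now fix a strong solution and a small $\varepsilon$ depending only on the surface tensions. We consider times $t\le T_0\le1$, where $T_0$ will be decreased finitely many times. In an $\varepsilon$-chart we denote the variable by $z$, write $\phi=\Phi_t\circ\kappa$, and define $N_{ij}$ by \eqref{DefN}. We may assume that $|\nabla\phi-\Id|\le2\varepsilon$. Distances, areas, and volumes in the variables $x$, $y$, and $z$ are comparable. Constants $C$ do not depend on $t$, on $M$, or on the varifold solution.

\subsection{Construction of the vector fields $\xi_i$}
Call a bounded function $f$ on a chart \emph{admissible} if $f$ and $Zf$ are continuous, are of class $C^2$ in space on each $\overline{K_i}$ away from the vertex, and satisfy
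\[
|Zf|\le C\ell^\alpha,\qquad|\nabla^kf|+|\nabla^kZf|\le C\varrho^{\alpha-k}\quad\text{for }k=1,2.
\]
We use the same term for functions defined only on the faces. By \eqref{boundsPhi}, $\nabla\phi$ is admissible. Smooth functions of admissible functions are admissible.

\begin{lemma}\label{LemFrame}
For every $\varepsilon$-chart there is, on a smaller concentric ball, an admissible function $R$ with values in $SO(3)$ such that $|R-\Id|\le C\varepsilon$ and $Re_{ij}=N_{ij}$ on $K_{ij}$ for all $i,j\in I$. The constant in front of $\varepsilon$ depends only on the surface tensions.
\end{lemma}

\begin{proof}
We begin with an observation for $|I|=4$. An admissible function satisfies $|Z^mf(z,t)-Z^mf(0,t)|\le C|z|\varrho^{\alpha-1}$ for $m=0,1$. The $k$-th derivatives of the functions in \eqref{conical} are $O(|z|^{-k})$, and $\varrho\le C|z|$. Consequently, gluing admissible functions by means of \eqref{conical} gives an admissible function, provided that they agree at the vertex.

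For each edge choose an adjacent face $ij$. Let $R_\tau$ be the rotation which takes $\tau$ to $\nabla\phi\,\tau/|\nabla\phi\,\tau|$ and $e_{ij}$ to $N_{ij}$. It is admissible. On the edge, \eqref{Herring} says that the three vectors $\sigma N$ form a triangle congruent to the one formed by the vectors $\sigma e$. Since $\nabla\phi$ is close to $\Id$, it follows that $R_\tau$ maps all three normals correctly there. Likewise, at a vertex there is a single rotation $R_v(t)$ taking all six $e_{ij}$ to $N_{ij}$, and every $R_\tau$ equals $R_v$ at the vertex.

Let $\Pi$ be the nearest-point projection onto $SO(3)$. According as $|I|=2,3,4$, let $R^0$ be
\[
\Id,\qquad R_\tau,\qquad\Pi\Big(R_v+\sum_\tau\psi_\tau(R_\tau-R_v)\Big).
\]
This function is admissible and has the required property on the edges. On $K_{ij}$, let $R^1$ be $R^0$ followed by the rotation of least angle which takes $R^0e_{ij}$ to $N_{ij}$. Then $R^1=R^0$ on the edges, so $R^1$ is admissible on the union of the faces.

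It remains to extend $R^1$. If $|I|=2$, extend it constantly in the normal direction. If $|I|=3$, write a point of $K_i$ as $s\tau+y_1\nu_{ij}+y_2\nu_{ik}$ and assign to it the value
\[
R^1(s\tau+y_1\nu_{ij})+R^1(s\tau+y_2\nu_{ik})-R^1(s\tau).
\]
If $|I|=4$, glue these extensions by \eqref{conical}, using $R_v$ on the support of $\psi_0$. Applying $\Pi$ gives $R$.
\end{proof}

Cover $\Sigma$ by the images of finitely many of the smaller balls, with exactly one centered at each vertex. Let $\eta_a(y)$, $a\ge1$, be subordinate nonnegative cutoffs such that $\eta_0=1-\sum_{a\ge1}\eta_a$ is nonnegative and vanishes near $\Sigma$. Near a vertex only one cutoff is nonzero. With $R_a$ from Lemma~\ref{LemFrame}, define
\begin{equation}\label{Defxi}
\xi_i=\sum_{a\ge1}\eta_aR_aq_i^{I_a}.
\end{equation}
Then $\xi_{ij}=\sum_{a\ge0}\eta_a\zeta^a_{ij}$, where $\zeta_{ij}^a=R_ae_{ij}^a$ and $\zeta^0_{ij}=0$. We put $I_0=\emptyset$. In particular, $|\xi_{ij}|\le1$, and $\xi_{ij}$ is the normal on the interface $\bar\Gamma_{ij}$ of the strong solution.

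For every unit vector $n$ we have $1-\xi_{ij}\cdot n=\sum_a\eta_a(1-\zeta^a_{ij}\cdot n)$, and by \eqref{absent}
\begin{equation}\label{tiltcontrol}
1-\zeta_{ij}^a\cdot n=\tfrac12|n-\zeta^a_{ij}|^2\quad\text{if }i,j\in I_a,\qquad1-\zeta_{ij}^a\cdot n\ge c\quad\text{otherwise.}
\end{equation}
In the chart $a$, the weight $\vartheta_i$ is comparable to $\min\{d_i,\varrho\}$ if $i\in I_a$, and it equals $\varrho$ otherwise.

\begin{lemma}\label{LemErrors}
For $i,j\in I_a$ we have, at the points of the chart where $d_{ij}\le2\ell$,
\begin{equation}\label{zetaN}
|\zeta^a_{ij}-N_{ij}|+|Z(\zeta^a_{ij}-N_{ij})|\le C\varrho^{\alpha-1}(\vartheta_i+\vartheta_j).
\end{equation}
Moreover, almost everywhere in $\R^3$,
\begin{equation}\label{phat}
|\hat p_i|+|Z\hat p_i|\le C\varrho^{\alpha-2}\vartheta_i.
\end{equation}
\end{lemma}

\begin{proof}
The function $\zeta^a_{ij}-N_{ij}$ is admissible and vanishes on $K_{ij}$. Integrate its gradient along the segment from $z$ to the nearest point of $K_{ij}$, or to the vertex if there is one and $d_{ij}>|z|/2$. This bounds the left-hand side of \eqref{zetaN} by $C\varrho^{\alpha-1}d_{ij}$. If there is a vertex, then $d_{ij}\le|z|$. So in all cases $d_{ij}\le C\varrho$, and \eqref{zetaN} follows from \eqref{distances}.

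By \eqref{boundsPhi} and Lemma~\ref{LemFrame}, within each phase we have
\[
|p_i|+|Zp_i|\le C\varrho^{\alpha-1},\qquad|\nabla p_i|+|\nabla Zp_i|\le C\varrho^{\alpha-2}.
\]
This gives \eqref{phat} where $\vartheta_i=\varrho$. In $O_i$ we have $\hat p_i=0$. It remains to consider $y\in O_j$, $j\ne i$, with $\dist(y,O_i)<\varrho$. For small $T_0$, such a point lies well inside a chart in which both phases are present.

We claim that $\hat p_i=\sigma_{ij}(\dv\xi_{ij}+B\cdot\xi_{ij})$ has limit zero on $\bar\Gamma_{ij}$ from the side of phase $j$. On this interface all $\zeta^a_{ij}$ which contribute equal the normal $\bar n_{ij}$, so the terms with $\nabla\eta_a$ cancel. Since $|\zeta^a_{ij}|\equiv1$, the one-sided divergence of $\zeta^a_{ij}$ equals its tangential divergence $-\bar\Hv\cdot\bar n_{ij}$. The claim now follows from \eqref{motion}. It holds at all times, so $Z\hat p_i$ has limit zero as well.

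Join $z$ to its nearest point on $K_{ij}$ by a segment in $\overline{K_j}$. If there is a vertex and $d_{ij}>|z|/2$, use instead a point of $K_{ij}$ of modulus $|z|$. As $\overline{K_j}$ is then a pointed convex cone, this segment stays at distance $c|z|$ from the vertex. In both cases $\varrho$ is comparable to $\varrho(z,t)$ along the segment, whose length is at most $Cd_{ij}\le Cd_i$. Integrating the gradient bounds proves \eqref{phat}.
\end{proof}

\subsection{A Hardy inequality for partitions}
All singular error terms will be bounded by $\cW=\cW_{vol}+\cW_{sur}$, where
\[
\cW_{vol}=\sum_i\int\chi_i\varrho^{\alpha-2}\vartheta_i\dx,\qquad\cW_{sur}=\sum_i\int_{\partial^*\Omega_i}\varrho^{\alpha-2}\vartheta_i^2\dH.
\]
Both quantities are finite, since $\vartheta_i\le\varrho$.

\begin{proposition}\label{PropHardy}
If $T_0$ is small enough, then for almost every $t\le T_0$
\begin{equation}\label{Hardy}
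\cW\le C\big(\ell^\alpha\cT+\ell^{\alpha-2}\cV\big).
\end{equation}
\end{proposition}

\begin{proof}
The only property of the varifold solution which we use is $E_*\ge E[\chi]$.

\emph{Step 1: The surface term.} For $i\in I_a$, the vectors $e_{ij}^a$ with $j\in I_a\setminus\{i\}$ are linearly independent. Choose $b_i^a$ with $b_i^a\cdot e_{ij}^a=2$ for these $j$. As $\varepsilon$ is small, $b_i^a\cdot\zeta_{ij}^a\ge\frac32$. For $i\notin I_a$, put $b_i^a=0$. By \eqref{tiltcontrol} and Young's inequality, the field $\beta_i=\sum_a\eta_ab_i^a$ satisfies
\[
1\le\beta_i\cdot n+C(1-\xi_{ij}\cdot n)
\]
for all $j\ne i$ and all unit vectors $n$.

The function $f=\varrho^{\alpha-2}\vartheta_i^2$ is continuous, with $f\le\ell^\alpha$ and $f+|\nabla f|\le C\varrho^{\alpha-2}\vartheta_i$. Multiply the last inequality by $f$, integrate over $\partial^*\Omega_i$, and apply the Gauss--Green formula to $f\beta_i$. We obtain
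\begin{equation}\label{surface}
\cW_{sur}\le C\cW_{vol}+C\ell^\alpha\cT.
\end{equation}

\emph{Step 2: Phases which are absent at a vertex.} The region $\{\varrho\ge c\ell\}$ contributes at most $C\ell^{\alpha-2}\cV$ to $\cW_{vol}$. It thus suffices to consider the ball $\{|z|<\ell\}$ in the chart of a vertex. We pull back the partition by $\phi$, denote the resulting normals by $\hat n$, and put $\omega_\ell=\omega(|z|/\ell)$. On the support of $\omega_\ell$ we have $\varrho\simeq|z|$ and $\xi_{ij}=\zeta_{ij}^a$.

Let $i\notin I$. Then $\vartheta_i\simeq|z|$, and by \eqref{tiltcontrol} the area of $\partial^*\Omega_i$ in $\{|z|<2\ell\}$ is at most $C\cT$. The Gauss--Green formula for $\omega_\ell|z|^{\alpha-1}z$ gives
\[
(2+\alpha)\int\chi_i\omega_\ell|z|^{\alpha-1}\dd z\le C\ell^\alpha\cT+C\ell^{\alpha-2}\cV.
\]

\emph{Step 3: Phases which are present at a vertex.} Let $i,j\in I$ be distinct, let $\theta$ be the opening angle of $K_{ij}$, and define
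\[
X(z)=\int_{K_{ij}}\frac{z'}{|z'|^2}|z-z'|^{\alpha-2}\dH(z')=\int_{K_{ij}\cap\mathbb S^2}\int_0^\infty v\,|z-sv|^{\alpha-2}\dd s\dd\mathcal H^1(v).
\]
Since $0<\alpha<1$, the first integral converges for $z\ne0$ and defines a continuous field, homogeneous of degree $\alpha-1$. The second expression shows that $\dv X=\theta|z|^{\alpha-2}$ in the sense of distributions. The values of $X$ lie in the convex cone $K_{ij}\subset\overline{K_i}$. Therefore
\begin{equation}\label{signs}
X\cdot e_{ij}=0,\qquad X\cdot e_{ik}\le0\quad\text{for all }k\in I\setminus\{i\}.
\end{equation}

The field $\omega_\ell(z\cdot e_{ij})_+X$ is continuous and bounded by $C\ell^\alpha$, and $(z\cdot e_{ij})_+\le C\vartheta_i$ on its support. The Gauss--Green formula and the first relation in \eqref{signs} give
\[
\theta\int\chi_i\omega_\ell(z\cdot e_{ij})_+|z|^{\alpha-2}\dd z\le C\ell^{\alpha-2}\cV+\sum_{k\ne i}\int_{\Gamma_{ik}}\omega_\ell(z\cdot e_{ij})_+X\cdot\hat n\dH.
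\]
The terms with $k\notin I$ are at most $C\ell^\alpha\cT$ by \eqref{tiltcontrol}.

Let $k\in I$. The map $n\mapsto\hat n=\nabla\phi^Tn/|\nabla\phi^Tn|$ is Lipschitz and takes $N_{ik}$ to $e_{ik}$. Hence \eqref{signs} and \eqref{zetaN} yield
\[
X\cdot\hat n\le X\cdot(\hat n-e_{ik})\le C\varrho^{\alpha-1}\big(|n_{ik}-\xi_{ik}|+\varrho^{\alpha-1}(\vartheta_i+\vartheta_k)\big).
\]
For any $\delta\in(0,1)$, the integrand on $\Gamma_{ik}$ is thus at most
\[
(\delta+C\ell^\alpha)\varrho^{\alpha-2}(\vartheta_i^2+\vartheta_k^2)+C\delta^{-1}\ell^\alpha|n_{ik}-\xi_{ik}|^2.
\]

\emph{Step 4: Conclusion.} We sum over $j$ using \eqref{distances}, and then over $i$ and the vertices. This gives
\[
\cW_{vol}\le C\ell^{\alpha-2}\cV+C\delta^{-1}\ell^\alpha\cT+C(\delta+\ell^\alpha)\cW_{sur}.
\]
Insert \eqref{surface}. For small $\delta$ and $T_0$, the resulting multiple of $\cW_{vol}$ can be absorbed. Using \eqref{surface} once more proves \eqref{Hardy}.
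\end{proof}

By \eqref{Esplit}, \eqref{phat}, and \eqref{Hardy}, the difference $\cE-\cT-\Lambda\cV$ is bounded in modulus by $C\ell^\alpha\cT+CM^{-1}\Lambda\cV$. For small $T_0$ and large $M$ we conclude that, for almost every $t\le T_0$,
\begin{equation}\label{coercive}
\tfrac12(\cT+\Lambda\cV)\le\cE\le\tfrac32(\cT+\Lambda\cV).
\end{equation}

\section{Weak-strong uniqueness of varifold solutions}

\subsection{Estimates for the terms in the relative entropy inequality}

\begin{lemma}\label{LemPost}
In the situation of Proposition~\ref{PropREI}, for almost every $t\le T_0$,
\begin{align*}
\cR_{diss}+\cR_{mult}&\le C\ell^{\alpha-2}\cT+CM^2\ell^{\alpha-2}\cW,\\
\cR_{tilt}&\le C\ell^{\alpha-2}\cT+C\ell^{-2}\cW,\\
\cR_{vol}&\le C\ell^{\alpha-2}\Lambda\cV+C\ell^{-2}\cW-\tfrac{1-\alpha}2\ell^{-2}\Lambda\cV.
\end{align*}
\end{lemma}

\begin{proof}
The first estimate follows from \eqref{boundsB} together with
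\[
|\xi_{ij}-n|^2\le2(1-\xi_{ij}\cdot n),\qquad\Lambda\le M\varrho^{\alpha-2},\qquad(\mu_t-\mu_{\chi(t)})(\R^3)\le\cT.
\]
For the third, note that $Z\vartheta_i\le\frac12\vartheta_i$ and $Z\Lambda=\frac{\alpha-2}2\Lambda$. Hence $D_t(\Lambda\vartheta_i)\le-\frac{1-\alpha}2\ell^{-2}\Lambda\vartheta_i$. The other terms in $\cR_{vol}$ are bounded by \eqref{phat} and \eqref{boundsB}.

We turn to $\cR_{tilt}$. Its integrand is affine in $\xi_{ij}$, and $D_t\eta_a=0$. The integrand therefore equals $\sum_a\eta_ar_a$, where, with $\zeta=\zeta^a_{ij}$,
\[
r_a=(1-\zeta\cdot n)\dv B-n\cdot\nabla B(n-\zeta)-n\cdot D_t\zeta.
\]
We have $|\nabla B|+|D_t\zeta|\le C\ell^{\alpha-2}$. If $i$ and $j$ are not both in $I_a$, then \eqref{tiltcontrol} gives $|r_a|\le C\ell^{\alpha-2}(1-\zeta\cdot n)$. Otherwise $|\zeta|\equiv1$, so that $\zeta\cdot D_t\zeta=0$ and
\[
r_a=(1-\zeta\cdot n)\dv B-(n-\zeta)\cdot\nabla B(n-\zeta)-(D_t\zeta+\nabla B^T\zeta)\cdot(n-\zeta).
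\]
We claim that
\begin{equation}\label{ra}
|r_a|\le C\ell^{\alpha-2}(1-\zeta\cdot n)+C\ell^{-2}\varrho^{\alpha-1}(\vartheta_i+\vartheta_j)|n-\zeta|.
\end{equation}
Where $d_{ij}>\ell$, we have $\vartheta_i+\vartheta_j\simeq\varrho\simeq\ell$, and \eqref{ra} is immediate. Where $d_{ij}\le\ell$, we use that $N=N_{ij}$ satisfies $D_tN+\nabla B^TN=(N\cdot\nabla BN)N$, by differentiation of \eqref{DefN}. Thus
\[
D_t\zeta+\nabla B^T\zeta=(N\cdot\nabla BN)\zeta+\big(D_t+\nabla B^T-N\cdot\nabla BN\big)(\zeta-N).
\]
Since $\zeta\cdot(n-\zeta)=-(1-\zeta\cdot n)$, the claim follows from \eqref{zetaN}.

By Young's inequality and $\varrho\le\ell$, the last term in \eqref{ra} is at most
\[
C\ell^{\alpha-2}|n-\zeta|^2+C\ell^{-2}\varrho^{\alpha-2}(\vartheta_i^2+\vartheta_j^2).
\]
Summation over $a$ and integration complete the proof.
\end{proof}

\subsection{The weak-strong uniqueness principle}

\begin{proof}[Proof of Theorem~\ref{ThmUniqueness}]
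Combine Proposition~\ref{PropREI}, Lemma~\ref{LemPost}, and \eqref{Hardy}. With a constant $C_1$ independent of $M$ and a constant $C_M$ depending on $M$, we obtain
\[
\frac{\mathrm d\cE}{\mathrm dt}\le C_M\ell^{\alpha-2}(\cT+\Lambda\cV)+\Big(C_1-\frac{1-\alpha}2M\Big)\ell^{\alpha-4}\cV.
\]
Fix $M$ so large that the last term is nonpositive and \eqref{coercive} holds. Then $\frac{\mathrm d}{\mathrm dt}\cE\le2C_Mt^{\alpha/2-1}\cE$. The coefficient is integrable at $t=0$, so Gronwall's lemma gives \eqref{stability} with a constant independent of $s$.

Suppose that both solutions have initial data $\chi^0$. By Remark~\ref{RemConsistent} and \eqref{holder}, $\|\chi(s)-\bar\chi(s)\|_{L^1}\le C\sqrt s$. Since $|B\cdot\xi_i+\Lambda\vartheta_i|\le CM\ell^{\alpha-1}$, the definition \eqref{DefE} gives
\[
\cE(s)\le E[\chi^0]-E[\bar\chi(s)]+CMs^{\alpha/2}\longrightarrow0\qquad\text{as }s\to0.
\]
Therefore $\cE=0$ on $(0,T_0]$, and $\cT=\cV=0$ for almost every $t\le T_0$. The identity $\cV=0$ means that $\chi_i\le\bar\chi_i$ for all $i$, and hence $\chi=\bar\chi$. By \eqref{holder} this holds for all $t\le T_0$. The identity $\cT=0$ gives $\mu_t=\mu_{\bar\chi(t)}$.

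It remains to pass to the whole interval. We do so under the weaker assumption of the last part of the theorem, which by Remark~\ref{RemConsistent} covers strong solutions. The energy equality forces the measures of that solution to be $\mu_{\bar\chi(t)}$ for almost every $t$.

Let $t_0\ge0$ be the supremum of the times up to which the two solutions agree, and suppose that $t_0<T$. By \eqref{holder}, $\chi(t_0)=\bar\chi(t_0)$. The measures determine the mean curvatures, so $E_*(t_0)=\bar E_*(t_0)=E[\bar\chi(t_0)]$. After a shift in time, both solutions are thus varifold solutions whose initial data are the regular cluster $\bar\chi(t_0)$.

Lowering the H\"older exponent if necessary, Theorem~\ref{ThmExistence} provides a strong solution with these data. By what we have just proved, both solutions coincide with it for a short time. This contradicts the choice of $t_0$.
\end{proof}

\section{Derivation of the relative entropy inequality}

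\begin{proof}[Proof of Proposition~\ref{PropREI}]
Put $h_i=B\cdot\xi_i+\Lambda\vartheta_i$ and $\mathcal L=D_t+\dv B$. Since $\bar\chi_i\vartheta_i=0$, the second identity in \eqref{calibrated} gives
\[
\cE=E_*+\sum_i\int\chi_ih_i\dx-\sum_i\int\bar\chi_ip_i\dx.
\]
Changing variables to $y$ shows that the last sum has derivative $\sum_i\int\bar\chi_i\mathcal Lp_i\dx$. Differentiation under the integral is justified because $|p_i|+|Zp_i|\le C\varrho^{\alpha-1}$.

For $t>0$, the function $h_i$ is continuous in $(x,t)$ and has locally integrable first derivatives. Outside a fixed ball it is constant in space, and zero if $i=P$. By mollification and truncation, \eqref{transport} therefore holds for $h_i$ between any two positive times. In particular, $\cE$ is locally absolutely continuous. We write $\partial_th_i=\mathcal Lh_i-\dv(h_iB)$, apply the Gauss--Green formula, and add \eqref{firstvar} with $X=B$. For almost every $t$, this yields
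\begin{equation}\label{raw}
\begin{aligned}
\frac{\mathrm d\cE}{\mathrm dt}={}&\int-|\Hv|^2+\Hv\cdot B+\dv_{\mu_t}B\dd\mu_t+\sum_{i<j}\int_{\Gamma_{ij}}(h_i-h_j)(\Hv-B)\cdot n\dH\\
&+\sum_i\int\chi_i\mathcal Lh_i-\bar\chi_i\mathcal Lp_i\dx.
\end{aligned}
\end{equation}

In the first integral, the measure $\mu_t-\mu_{\chi(t)}$ contributes at most $\cR_{mult}$. At almost every point of $\Gamma_{ij}$ the tangent plane of $\mu_t$ is $n^\perp$. So there $\Hv=(\Hv\cdot n)n$ and $\dv_{\mu_t}B=\dv B-n\cdot\nabla Bn$. With $w=(\Hv-B)\cdot n$, we find
\begin{align*}
-|\Hv|^2+\Hv\cdot B+\frac{h_i-h_j}{\sigma_{ij}}w&=-w^2+\Big(B\cdot(\xi_{ij}-n)+\Lambda\frac{\vartheta_i-\vartheta_j}{\sigma_{ij}}\Big)w\\
&\le-\frac12w^2+\frac12\Big|B\cdot(\xi_{ij}-n)+\Lambda\frac{\vartheta_i-\vartheta_j}{\sigma_{ij}}\Big|^2.
\end{align*}
This accounts for the dissipation term and for $\cR_{diss}$.

In the second line of \eqref{raw}, insert $h_i=p_i+\Lambda\vartheta_i-\dv\xi_i$. Since $\sum_i\chi_i=1$ and $D_t\bar\chi_j=0$, this line equals
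\[
\cR_{vol}-\sum_i\int\chi_i\mathcal L(\dv\xi_i)\dx.
\]
To compute the last sum, apply the Gauss--Green formula to $\xi_i(\cdot,s)$ on the set $\Phi_s\circ\Phi_t^{-1}(\Omega_i(t))$, and differentiate at $s=t$. The oriented area element $n\dH$ has derivative $(\dv B-\nabla B^T)n\dH$, so
\[
\sum_i\int\chi_i\mathcal L(\dv\xi_i)\dx=\sum_{i<j}\sigma_{ij}\int_{\Gamma_{ij}}n\cdot\big(D_t\xi_{ij}+\xi_{ij}\dv B-\nabla B\,\xi_{ij}\big)\dH.
\]
Subtracting this from the remaining term $\sum_{i<j}\sigma_{ij}\int_{\Gamma_{ij}}\dv B-n\cdot\nabla Bn\dH$ gives $\cR_{tilt}$.
\end{proof}

\end{document}
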